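\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Rank}{Rank}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}

\title[Sharp large deviations for the rank]{The sharp large deviation rate for the rank of a random symmetric matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
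Let $A$ be a uniformly random $n\times n$ symmetric matrix with $\pm1$ entries. We prove that, uniformly over $1\le k\le n-1$,
$$
\PP(\Rank A\le n-k)=2^{-(1+o(1))\min\{kn-k^2/2,\ (n+k)^2/8\}}.
$$
In particular the rate has a phase transition at $k=n/5$. We also find the exact rate for every entry distribution with finitely many rational values, for dense Erd\H{o}s--R\'enyi graphs, and, when $k$ is proportional to $n$, for arbitrary entry distributions. The same method shows that a matrix with independent uniform signs has corank at least $k$ with probability $(1/2+o(1))^{kn}$ in this whole range, as conjectured by Hunter, Kwan, Sauermann and Sawhney.
\end{abstract}
\maketitle

\section{Introduction}

Write $A\in\Sym_n(\zeta)$ for an $n\times n$ symmetric matrix whose entries on and above the diagonal are independent copies of a real random variable $\zeta$. In this paper we determine the exponential rate of $\PP(\Rank A\le n-k)$, including the leading constant, over the whole range of the corank $k$. We do the same for the adjacency matrix of the random graph $G(n,p)$ with $p$ fixed.

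The case $k=1$ is the singularity problem. For symmetric Bernoulli matrices, Costello, Tao and Vu \cite{CTV} showed that the singularity probability tends to zero. After a series of improvements, Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} showed that it is exponentially small. Two recent preprints of OpenAI \cite{OAI1,OAI2} identify the rate: it is $(1/2+o(1))^n$ for uniform signs and $(p^2+(1-p)^2+o(1))^n$ for signs with bias $p$.

For growing corank, Han \cite{Han} proved that
\begin{equation}\label{eq:han}
\PP(\Rank A\le n-k)\le e^{-c'kn},\qquad 1\le k\le c\sqrt n,
\end{equation}
when $\zeta$ is subgaussian with mean $0$ and variance $1$. Liang, Yu and Yu \cite{LYY} then obtained the bound $2e^{-c'kn}$ for all $1\le k\le n$, assuming only that the atoms of the entries are bounded away from one. These results do not identify the constant $c'$. To our knowledge the exact rate was not known for any $k\ge2$, even for uniform signs.

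More is known for a matrix $M$ with independent entries. For uniform signs, Kahn, Koml\'os and Szemer\'edi \cite{KKS} proved an exponential singularity bound, Tikhomirov \cite{Tik} found the rate, and Hu, Song and Wu \cite{HSW} found the asymptotics. The analogue of \eqref{eq:han} is due to Rudelson \cite{Rud}. It was extended to all $k$ by Hunter, Kwan, Sauermann and Sawhney \cite{HKSS} for signs, and by Polavarapu \cite{Pol} for general entries. It is conjectured in \cite{HKSS} (and in \cite{Vu} for fixed $k$) that for uniform signs
\begin{equation}\label{eq:conj}
\PP(\Rank M\le n-k)=(1/2+o(1))^{kn}.
\end{equation}
The sharp rate for Bernoulli entries was proved for fixed $k$ by Jain, Sah and Sawhney \cite{JSS}, and for $k=o(\sqrt{\log n})$ by Song and Wang \cite{SW}.

To state our results, let $\mu(a)=\PP(\zeta=a)$ and put
$$
\beta=\max_a\mu(a),\qquad \beta_k=\max\Big\{\mu(0),\ \Big(\sum_a\mu(a)^{k+1}\Big)^{1/k}\Big\}.
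$$
Since $\sum_a\mu(a)^{k+1}=\E\mu(\zeta)^k$, the sequence $\beta_k$ is nondecreasing and tends to $\beta$. For uniform signs, $\beta_k=1/2$ for every $k$. Also put
$$
\Phi(n,k)=\min\Big\{kn-\frac{k^2}2,\ \frac{(n+k)^2}8\Big\}
=\begin{cases}kn-k^2/2,&k\le n/5,\\ (n+k)^2/8,&n/5\le k\le n.\end{cases}
$$

\begin{theorem}\label{thm:main}
Let $\zeta$ be a non-constant random variable taking finitely many rational values, and let $A\in\Sym_n(\zeta)$. Then, uniformly over $1\le k\le n-1$,
$$
\PP(\Rank A\le n-k)=\beta_k^{(1+o(1))\Phi(n,k)}.
$$
\end{theorem}

\begin{remark}
For $k\le n/5$ the rate is attained by $k$ zero rows or by $k+1$ equal rows. For $k\ge n/5$ it is attained by a constant principal block of size about $(n+k)/2$. The same two configurations compete in the Erd\H{o}s--Gallai theorem on matchings \cite{EG}, and in Meshulam's bound \cite{Mes} for linear spaces of symmetric matrices of bounded rank.
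\end{remark}

When $k$ is proportional to $n$ we need no arithmetic or moment assumption, and we can allow any deterministic shift.

\begin{theorem}\label{thm:general}
Let $\zeta$ be any real random variable whose largest atom $\beta$ lies in $(0,1)$, and let $A\in\Sym_n(\zeta)$. Uniformly over real symmetric matrices $F$ and $1\le k\le n-1$,
$$
\PP(\Rank(A+F)\le n-k)\le\beta^{\Phi(n,k)+o(n^2)},
$$
and equality holds for $F=0$.
\end{theorem}

For random graphs we obtain the following.

\begin{theorem}\label{thm:graph}
Fix $p\in(0,1)$ and let $A$ be the adjacency matrix of $G(n,p)$. If $p\le1/2$, then uniformly over $1\le k\le n$,
$$
\PP(\Rank A\le n-k)=(1-p)^{(1+o(1))\Phi(n,k)}.
$$
If $p>1/2$ and $\omega(n)\to\infty$, then uniformly over $1\le k\le n-\omega(n)$,
$$
\PP(\Rank A\le n-k)=\big(p^{k+1}+(1-p)^{k+1}\big)^{(1+o(1))\Phi(n,k)/k}.
$$
\end{theorem}

The proof also applies to independent entries, where it settles \eqref{eq:conj}.

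\begin{theorem}\label{thm:iid}
Let $\zeta$ be as in Theorem \ref{thm:main}, and let $M$ be an $n\times n$ matrix whose entries are independent copies of $\zeta$. Then, uniformly over $1\le k\le n-1$,
$$
\PP(\Rank M\le n-k)=\beta_k^{(1+o(1))kn}.
$$
\end{theorem}

\begin{remark}
For $k=o(n)$ our argument needs the entries to be bounded integers after scaling. We do not obtain the sharp rate in that range for other distributions, so Theorem \ref{thm:main} does not have the generality of \cite{Han,LYY}.
\end{remark}

\subsection{Main ideas of the proof}

Our approach is arithmetic, and the closest earlier work is \cite{OAI1}. That paper applies the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS} to the singularity problem, and covers the subspaces of small height by few balls in the rank distance. It also studies the last column through the group $\Z^m/B\Z^m$ of a nonsingular minor $B$, the denominators of its pairing, and the number of cube points in sublattices. We use all of these ideas. In particular Theorem \ref{thm:cover} below is a version of the low-height cover of \cite{OAI1}. We include a different proof of it, so that no result of \cite{OAI1} is assumed. As in \cite{Han}, we pass to a principal minor of full rank and use the independence of the remaining columns.

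Three further steps take us from $k=1$ to all $k$.

The first concerns $k$ proportional to $n$. We show that, up to a factor $e^{\eps n}$, the probability that a random vector lies in a subspace $V$ is explained by a subspace $W$ which is nearly contained in $V$ and comes from a fixed family of size $e^{o(n^2)}$. Symmetry then confines each new column, in effect, to the radical of the form $x^\top B^{-1}y$ on $W$. A large radical makes the new columns cheap but makes $B$ expensive. Balancing the two costs gives $\Phi$.

The second step shows that, outside an event of probability $e^{-cm^2}$, every lattice of index at least $m^{\delta m}$ containing the columns of $B$ has few points with bounded coordinates. This exceptional event is negligible for every $k=o(n)$.

The third step is deterministic. If the minors of a singular matrix have this property and a real analogue of it, then one of its columns lies in a list of size $e^{\eps n}$ determined by the rest of the matrix. Deleting that column and the matching row lowers the corank by at most one. We can therefore repeat the step $k$ times, and gain a factor of about $\beta^n$ each time. This replaces the potential function argument of \cite{OAI1}.

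Section \ref{sec:prep} collects the tools. The three steps are carried out in Sections \ref{sec:linear}, \ref{sec:good} and \ref{sec:predict}, and the theorems are deduced in Section \ref{sec:final}. Three auxiliary results are proved in Section \ref{sec:tech}.

\subsection{A list of notations}

We write $[n]=\{1,\dots,n\}$, $|x|$ for the Euclidean norm, $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm, and $e_j$ for the standard basis vectors. The orthogonal projection onto $W$ is $P_W$, and the projection onto the first $m$ coordinates is $\pi_m$. The rank distance between subspaces is
$$
\dist(U,W)=\dim(U+W)-\dim(U\cap W)=\Rank(P_U-P_W).
$$
Constants $c,C>0$ may depend on $\zeta$ and on parameters already fixed. Dimensions are always large in terms of these parameters.

For upper bounds we condition on the diagonal of $A$. Thus the \emph{symmetric model} has a deterministic diagonal and independent copies of $\zeta$ above it, and our bounds are uniform in the diagonal. In the \emph{independent model} all entries are independent copies of $\zeta$.

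Except in Section \ref{sec:linear} and the proof of Theorem \ref{thm:general}, we scale $\zeta$ so that its support $\Sigma$ consists of integers in $[-b,b]$, and the diagonal entries are also integers in $[-b,b]$. A \emph{box point} is an integer vector with all coordinates in $[-b,b]$. We also write $\mu$ for the product measure on $\Sigma^m$.

\section{Technical preparations}\label{sec:prep}

\subsection{Lattices and heights}

The determinant $\det L$ of a Euclidean lattice is its covolume in its own span, with $\det\{0\}=1$. Sublattices may have any rank. If $L\subset\Lambda$ is primitive, that is $L=\Lambda\cap\Span L$, we identify $\Lambda/L$ with the projection of $\Lambda$ onto $(\Span L)^\perp$. Then $\det(\Lambda/L)=\det\Lambda/\det L$.

Every sublattice of $\Z^n$ has determinant at least $1$. The \emph{height} of a rational subspace $W\subset\R^n$ is $H(W)=\det(W\cap\Z^n)$. It follows that
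\begin{equation}\label{eq:proj}
\det(P_{W^\perp}\Z^n)=H(W)^{-1},\qquad \det L\ge H(W)^{-1}\ \text{ for every sublattice }L\subset P_{W^\perp}\Z^n .
\end{equation}
The lattice $P_W\Z^n$ is dual to $W\cap\Z^n$, so it contains $W\cap\Z^n$ with index $H(W)^2$.

\begin{lemma}\label{lem:volume}
If a lattice $L$ of rank $s$ contains $s$ independent vectors of length at most $R$, then it has at most $(CR)^s/\det L$ points of length at most $R\sqrt s$.
\end{lemma}

\begin{proof}
By Gram--Schmidt, the covering radius is at most $R\sqrt s/2$. So the Voronoi cells of these points lie in a ball of radius $2R\sqrt s$, whose volume is at most $(CR)^s$.
\end{proof}

\begin{theorem}[Reverse Minkowski theorem, {\cite[Theorem 1.2]{RS}}]\label{thm:RM}
Let $L$ be a lattice of rank $s\ge1$ all of whose sublattices have determinant at least $1$. Then $\sum_{y\in L}e^{-\pi t^2|y|^2}\le3/2$ for $t=10(\log s+2)$.
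\end{theorem}

As in \cite{OAI1}, we apply it after removing a sublattice of minimal normalized determinant.

\begin{lemma}\label{lem:dense}
Let $\Lambda$ be a Euclidean lattice of rank at most $n$, and let $\lambda>0$. There is a sublattice $L$ with $\det L\le\lambda^{\Rank L}$ such that, for every $R$, the points of $\Lambda$ of length at most $R$ lie in at most $2\exp(CR^2\lambda^{-2}\log^2n)$ cosets of $L$. For $\lambda=\log^2n$ and $R=O(\sqrt n)$ this number is $e^{o(n)}$.
\end{lemma}

\begin{proof}
Choose $L$ minimizing $\lambda^{-\Rank L}\det L$. The minimum exists because only finitely many sublattices have determinant below a given bound. It is at most $1$, and $L$ is primitive. By minimality every sublattice of $\lambda^{-1}(\Lambda/L)$ has determinant at least $1$. Now apply Theorem \ref{thm:RM}.
\end{proof}

The next theorem appears in \cite{OAI1} for heights up to $\exp(n(\log\log n)^{O(1)})$, with correspondingly weaker error terms. That form would be enough for us. Our proof is in Section \ref{sec:coverproof}.

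\begin{theorem}\label{thm:cover}
Let $\ell=(\log n)^{1/5}$. There is a family $\mathcal N_n$ of at most $\exp(Cn^2/\ell)$ rational subspaces of $\R^n$, each of height at most $e^{\ell n}$, such that every rational subspace of height at most $e^{\ell n}$ is within rank distance $Cn/\ell^4$ of a member of $\mathcal N_n$.
\end{theorem}

\subsection{Product measures}

On an affine subspace of $\R^m$ of dimension $d$, some $d$ coordinates determine the others. So it contains at most $(2b+1)^d$ box points, and a vector of independent copies of $\zeta$ lies in it with probability at most $\beta^{m-d}$. We call this Odlyzko's bound \cite{Odl}. The next two lemmas are proved in Section \ref{sec:other}.

\begin{lemma}\label{lem:subspace}
If $V\subset\R^m$ is a linear subspace of codimension $s\le k$, then $\mu(V\cap\Sigma^m)\le\beta_k^{s}$.
\end{lemma}

\begin{lemma}\label{lem:sumset}
For every $\mathcal X\subset\Sigma^m$, the sumset $\mathcal X+\dots+\mathcal X$ with $m$ summands has at least $(cm/\log m)^m\mu(\mathcal X)^{C\log m}$ elements, where $c,C$ depend only on $\zeta$.
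\end{lemma}

\section{Corank proportional to the dimension}\label{sec:linear}

In this section $\zeta$ is any real random variable with largest atom $\beta\in(0,1)$. We prove the following.

\begin{proposition}\label{prop:linear}
Let $A$ and $M$ follow the symmetric and the independent model. Uniformly in $1\le k\le n$ and in the real symmetric matrix $F$,
$$
\PP(\Rank(A+F)\le n-k)\le\beta^{\Phi(n,k)-o(n^2)},\qquad \PP(\Rank M\le n-k)\le\beta^{kn-o(n^2)}.
$$
\end{proposition}

Fix a small $\eps>0$. It suffices to prove these bounds with error $O(\eps n^2)$, where the implied constant is absolute.

\subsection{A small family of controlling subspaces}

\begin{definition}
Let $m\le n$ and let $D,W\subset\R^m$ be subspaces. We say that $W$ \emph{controls} $D$ if
$$
\PP(X\in x+D)\le\beta^{|J|-\dim(D\cap W)-5\eps n}
$$
for all $x\in\R^m$ and $J\subset[m]$, where $X$ has independent copies of $\zeta$ in the coordinates $J$ and zeros elsewhere.
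\end{definition}

\begin{lemma}\label{lem:control}
For each $m\le n$ there is a family $\mathcal F_m$ of $e^{o(n^2)}$ subspaces of $\R^m$ with the following property. For any subspaces $V,W'\subset\R^m$ there is $W''\in\mathcal F_m$ such that $W=W'+W''$ controls every subspace of $V+W$, and
$$
\dim(V+W)\le\dim(V+W')+o(n).
$$
\end{lemma}

\begin{proof}
We may assume that $\zeta$ is purely atomic. Indeed, condition on which coordinates of $X$ come from the non-atomic part of the law, and on the values of the other coordinates. The event $X\in x+D$ then either has probability zero or holds for all values of the remaining coordinates. So its probability does not decrease if we replace the non-atomic part by a uniform distribution on $\lceil1/\beta\rceil$ new points. This does not change $\beta$.

Choose $\tau>0$ with $2\tau^\eps\le\beta$ and $1+\tau\le\beta^{-\eps}$. Choose $\Sigma_0=\{\alpha_1,\dots,\alpha_g\}$ with $\PP(\zeta\notin\Sigma_0)\le\tau$. Define a linear map $\iota:\R^{gn}\to\R^m$ by $\iota(y)_j=\sum_s\alpha_sy_{j,s}$. Each point of $(\Sigma_0\cup\{0\})^m$ is the image of a $0/1$ vector of length at most $\sqrt n$. Let $\mathcal F_m$ consist of all sums of at most $1/\eps$ subspaces $\iota(W_0)$ with $W_0\in\mathcal N_{gn}$.

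Start with $W=W'$. Apply Lemma \ref{lem:dense} with $\lambda=\log^2(gn)$ to $\iota^{-1}(V+W)\cap\Z^{gn}$, obtaining $L$, and put $\widetilde W=W+\iota(\Span L)$. If $\dim\widetilde W\le\dim W+2\eps n$, stop. Otherwise, since $H(\Span L)\le\lambda^{gn}$, Theorem \ref{thm:cover} gives $W_0\in\mathcal N_{gn}$ within distance $o(n)$ of $\Span L$. Replace $W$ by $W+\iota(W_0)$ and repeat. Each round increases $\dim W$ by at least $\eps n$ and $\dim(V+W)$ by $o(n)$. So we stop after at most $1/\eps$ rounds.

Now let $D\subset V+W$. By Lemma \ref{lem:dense}, applied to differences of the $0/1$ vectors, the points of $(\Sigma_0\cup\{0\})^m$ in any translate of $D$ lie in $e^{o(n)}$ translates of $D\cap\widetilde W$. This space has dimension at most $\dim(D\cap W)+2\eps n$. Sum over the set $E\subset J$ of coordinates at which $X$ is outside $\Sigma_0$, condition on their values, and apply Odlyzko's bound to the others. We get
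$$
\PP(X\in x+D)\le2^n\tau^{\eps n}+\sum_{|E|\le\eps n}\tau^{|E|}e^{o(n)}\beta^{|J|-\dim(D\cap W)-3\eps n}.
$$
By the choice of $\tau$, this is at most $\beta^{|J|-\dim(D\cap W)-5\eps n}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear} for the independent model]
Apply Lemma \ref{lem:control} to the column space of $M$, with $W'=0$. By a union bound we may fix $W$. Its dimension $a$ is at most $n-k+o(n)$. At least $k+a-o(n)$ columns lie in the span of $W$ and the earlier columns, and we fix their positions at a cost of $2^n$. Each such span contains $W$ and is controlled by $W$. Exposing the columns in order, we obtain the bound $\beta^{(k+a)(n-a)-O(\eps n^2)}$. Finally, $(k+a)(n-a)=kn+a(n-k-a)\ge kn-o(n^2)$.
\end{proof}

\subsection{Exposing the columns of a symmetric matrix}

Put $Z=A+F$, and let $Z_m$ be its leading $m\times m$ block. Since $\Phi(n,k)$ increases with $k$, it suffices to treat the event that $Z$ has rank exactly $r=n-k$. Such a matrix has a nonsingular principal minor of size $r$. At a cost of $2^n$, we assume that $B=Z_r$ is nonsingular.

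Choose integers $r=m_0<m_1<\dots<m_T=n$ with gaps at most $\eps n$ and $T\le2/\eps$. Let $V_t$ be the column space of $Z_{m_t}$. Then $V_t=\pi_{m_t}V_T$, and $\pi_r$ maps $V_t$ bijectively onto $\R^r$. Apply Lemma \ref{lem:control} for $t=T,T-1,\dots,0$, with $V=V_t$ and $W'=\pi_{m_t}W_{t+1}$, starting from $W'=0$. This gives subspaces $W_t\supset\pi_{m_t}W_{t+1}$ such that for all $t$,
\begin{equation}\label{eq:Wt}
\dim(V_t+W_t)\le r+\eps^2n,\qquad W_t\text{ controls every subspace of }V_t+W_t.
\end{equation}
There are $e^{o(n^2)}$ possible sequences $(W_t)$. Fix one, and let $\mathcal E$ be the event that $\Rank Z=\Rank B=r$ and \eqref{eq:Wt} holds for all $t$. Put
$$
U_t=\pi_rW_t,\qquad a_t=\dim U_t,\qquad d_t=\dim\{y\in U_t:B^{-1}y\perp U_t\}.
$$
The spaces $U_0\supset U_1\supset\cdots$ are deterministic. The number $d_t$ depends only on $B$, and $d_t\le\min(a_t,r-a_t)\le r/2$.

\begin{lemma}\label{lem:expose}
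If $t<T$ and $\max_{t\le u<T}d_u\le\theta\le r$, then
$$
\PP(\mathcal E\mid Z_{m_t})\le\beta^{(n^2-m_t^2)/2-(n-m_t)\theta-O(\eps n^2)}.
$$
\end{lemma}

\begin{proof}
Consider a block of indices $m_u<i\le m_{u+1}$ with $u\ge t$, and let $x_i=\pi_{m_u}Ze_i$. On $\mathcal E$ we have $x_i\in V_u$, and $\kappa_i=B^{-1}\pi_rx_i-e_i$ lies in $\ker Z_{m_{u+1}}=V_{u+1}^\perp$. Here vectors are padded with zeros. Let $\phi$ be the orthogonal projection onto $W_{u+1}$. By \eqref{eq:Wt},
$$
\dim\phi(V_{u+1}^\perp)=\dim(V_{u+1}+W_{u+1})-r\le\eps^2n.
$$
Let $K_i=\Span\{\phi\kappa_j:m_u<j<i\}$, and call $i$ \emph{regular} if $\phi\kappa_i\in K_i$. On $\mathcal E$ we have $\dim K_i\le\eps^2n$, and each block has at most $\eps^2n$ indices that are not regular. So there are at most $2\eps n$ such indices in total. Fix the set of regular indices at a cost of $2^n$.

Let $i$ be regular and condition on $Z_{i-1}$. The requirements $x_i\in V_u$ and $\phi\kappa_i\in K_i$ confine $x_i$ to a translate of
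$$
D=\{y\in V_u:\phi(B^{-1}\pi_ry)\in K_i\}.
$$
Unless $\mathcal E$ has already failed, $W_u$ controls $D$. For $z\in\R^r$, we have $\phi z=0$ exactly when $z\perp U_{u+1}$. Since $\pi_r$ maps $D\cap W_u$ injectively into $U_u$,
$$
\dim(D\cap W_u)\le\eps^2n+\dim\{y\in U_u:B^{-1}y\perp U_{u+1}\}\le\eps^2n+d_u+a_u-a_{u+1}.
$$
So the requirements have conditional probability at most $\beta^{i-\theta-(a_u-a_{u+1})-O(\eps n)}$. Multiply these bounds over the regular $i$. Each block has at most $\eps n$ indices, so the terms $a_u-a_{u+1}$ contribute at most $\eps n^2$ in total.
\end{proof}

Taking $t=0$ and $\theta=r/2$, and letting $\eps\to0$, we get a first estimate, uniform in $F$ and $k$:
\begin{equation}\label{eq:weak}
\PP(\Rank(A+F)=n-k)\le\beta^{kn/2-o(n^2)}.
\end{equation}

\subsection{The cost of a large radical}

\begin{proof}[Proof of Proposition \ref{prop:linear} for the symmetric model]
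Define $\theta_t=d_t$ if $a_t\le r/2$, and $\theta_t=r-a_t$ otherwise. Then $d_t\le\theta_t\le r/2$. By a union bound, fix the value $\theta=\max_{t<T}\theta_t$ and an index $t$ attaining it. This is a condition on $B$ alone. We claim that $\mathcal E$ and this condition hold together with probability at most $\beta^{f(\theta)-O(\eps n^2)}$, where
$$
f(\theta)=\frac{n^2-r^2}2-k\theta+\frac{r\theta}4.
$$
This suffices, because $f$ is linear, $f(0)=kn-k^2/2$ and $f(r/2)=(n+k)^2/8$.

\emph{Case 1: $a_t\le r/2$.} The space $U_t^\perp\subset\R^r$ has dimension $s\ge r/2$. The form $B$ restricted to it has radical $\{z\in U_t^\perp:Bz\in U_t\}$, which has dimension $\theta$. There are a set $J\subset[r]$ of size $s$ and a basis $(b_j)_{j\in J}$ of $U_t^\perp$ with $b_j-e_j$ supported outside $J$. Condition on the entries outside $J\times J$. Then $(b_i^\top Bb_j)_{i,j\in J}$ is a deterministic symmetric shift of $A_{J\times J}$. By \eqref{eq:weak} in dimension $s$, it has corank $\theta$ with probability at most $\beta^{r\theta/4-o(n^2)}$. Now apply Lemma \ref{lem:expose} from the index $0$.

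\emph{Case 2: $a=a_t>r/2$.} Here $\theta=r-a$. Write $m=m_t$. We bound the probability that $Z_m$ has rank $r$ and satisfies \eqref{eq:Wt}, with $B$ nonsingular. Choose $I\subset[m]$ such that $W_t$ projects bijectively onto $\R^I$. By \eqref{eq:Wt}, $W_t\cap V_t$ has codimension at most $\eps^2n$ in $W_t$, so $a\le|I|\le a+\eps^2n$.

Expose the block $I\times I$, then the rows of $Z_m$ indexed by $I$, then the other rows. When a row is exposed, its coordinates in $I$ are already known. Let $Y$ be the span of $W_t$ and the earlier rows. If the row lies in $Y$, then its new entries lie in a translate of $D=\{y\in Y:y_i=0\text{ for }i\in I\}$. This space is controlled by $W_t$ and meets $W_t$ only in $0$. So a row with $w$ new entries lies in $Y$ with probability at most $\beta^{w-5\eps n}$.

By \eqref{eq:Wt}, at most $\theta+\eps^2n$ rows fail to lie in their space $Y$, and we fix their positions at a cost of $2^n$. Each has at most $m-a$ new entries. The total number of new entries is $\binom m2-\binom{|I|}2$. Hence the probability is at most $\beta^{(m^2-a^2)/2-\theta(m-a)-O(\eps n^2)}$. Multiplying by the bound of Lemma \ref{lem:expose} and using $a=r-\theta$, we get the exponent
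$$
\frac{n^2-a^2}2-\theta(n-a)=\frac{n^2-r^2}2-k\theta+\theta\Big(r-\frac{3\theta}2\Big)\ge f(\theta),
$$
since $\theta\le r/2$.
\end{proof}

\section{Ruling out lattices with many box points}\label{sec:good}

We return to bounded integer entries. For a nonsingular integer matrix $B$ of size $m$, write $G=\Z^m/B\Z^m$. If the entries lie in $[-b,b]$, then $|G|=|\det B|\le m^m$ by Hadamard's inequality.

\begin{definition}
A nonsingular $m\times m$ matrix $B$ with integer entries in $[-b,b]$ is \emph{$\delta$-good} if the following hold.
\begin{enumerate}
\item[(G1)] Every lattice $\Lambda$ with $B\Z^m\subset\Lambda\subset\Z^m$ and $[\Z^m:\Lambda]\ge m^{\delta m}$ contains at most $e^{\delta m}$ box points.
\item[(G2)] If $|\det B|<m^{m/4}$, then at most $e^{\delta m}$ box points $x$ satisfy $|B^{-1}x|\le m^2$.
\end{enumerate}
\end{definition}

In this section $B$ is an $m\times m$ matrix from either model. Our goal is the following.

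\begin{proposition}\label{prop:good}
For every $\delta\in(0,1/100)$ there is $c>0$ such that
$$
\PP(B\text{ is nonsingular and not $\delta$-good})\le e^{-cm^2}.
$$
\end{proposition}

\subsection{Properties that fail with probability $e^{-cm^2}$}

\begin{lemma}\label{lem:typical}
Fix $\eta>0$. With probability at least $1-e^{-cm^2}$, the following hold.
\begin{enumerate}
\item At most $\eta m$ singular values of $B$ are less than $m^{1/3}$.
\item If $B$ is nonsingular, then $|G/qG|\le C^mq^{\eta m}$ for every integer $q\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use \cite[Theorem 1.1]{GZ}: for a symmetric matrix with independent uniformly bounded entries and a convex Lipschitz function $f$, the statistic $m^{-1}\operatorname{tr}f(B/\sqrt m)$ deviates from its mean by a fixed amount with probability at most $e^{-cm^2}$. The function $f(x)=\max(0,1-|x|/\tau)$ is a difference of two such functions. By the semicircle law the mean of its statistic is $O(\tau)+o(1)$; the mean of $\zeta$ and the bounded diagonal do not affect the limit law. Take $\tau$ small. For the independent model, apply this to $\left(\begin{smallmatrix}0&B\\B^\top&0\end{smallmatrix}\right)$ and use the quarter-circle law.

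(2) Let $n(p,e)$ be the number of invariant factors of $B$ divisible by the prime power $p^e$. Then $|G/qG|=\prod_{p^e\mid q,\,e\ge1}p^{n(p,e)}$. So it suffices to show that $n(p,e)<s=\lceil\eta m\rceil$ whenever $2b<p^e\le m^m$.

Suppose that $n(p,e)\ge s$. By the Smith normal form, there is a set $J$ of $s$ columns that are integer combinations of the other columns modulo $p^e$. There is a similar set $I$ of rows, and we take $I=J$ in the symmetric model. The congruence $B_{I^c\times J^c}Y\equiv B_{I^c\times J}$ has a solution, and every solution satisfies $B_{I\times J}\equiv B_{I\times J^c}Y$. Since $p^e>2b$, the block $B_{I\times J}$ is determined by the other entries. A union bound over $p^e$, $I$ and $J$ gives probability at most $m^m4^m\beta^{s(s-1)/2}$.
\end{proof}

\begin{lemma}\label{lem:relations}
Fix $\theta,\eta\in(0,1)$. There is $C_1=C_1(\theta)$ such that the following holds with probability at least $1-e^{-cm^2}$. For every $W\in\mathcal N_m$ with $\dim W\ge\theta m$, there are an integer $1\le q\le m^{C_1}$ and a set $\mathcal X\subset\Sigma^m$ with $\mu(\mathcal X)\ge e^{-\eta m}$ such that for all $x,x'\in\mathcal X$,
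$$
q(x-x')\in Bz+W\quad\text{for some }z\in\Z^m\text{ with }|z|\le m^{C_1}.
$$
\end{lemma}

\begin{proof}
Since $|\mathcal N_m|=e^{o(m^2)}$, we may fix $W$. Let $a=\dim W$ and $Q=m^{\lceil8/\theta\rceil}$. Partition $[m]$ into at most $6/\theta$ sets of size at most $\theta m/4$, and let $J$ be one of them. Condition on $B_{J^c\times J^c}$ and expose the columns $x_j$, $j\notin J$, in increasing order. In both models, their coordinates in $J$ are independent copies of $\zeta$. Call $x_j$ \emph{reducible} if
\begin{equation}\label{eq:reducible}
q'x_j-\sum_{i<j,\ i\notin J}z_ix_i\in W\quad\text{for some integers }1\le q'\le Q,\ |z_i|\le Q.
\end{equation}

We argue as in Siegel's lemma. Let $E\subset J^c$ index the columns that are not reducible. The sums $\sum_{j\in E}z_jx_j$ with $0\le z_j\le Q$ are distinct modulo $W$, and have length at most $bQm^{3/2}$. The lattice $P_{W^\perp}\Z^m$ is generated by vectors of length at most $1$. So Lemma \ref{lem:volume} and \eqref{eq:proj} give
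$$
Q^{|E|}\le(CQm^{3/2})^{m-a}H(W)\le Q^{m-a}m^{2m}.
$$
Hence $|E|\le m-3\theta m/4$, and at least $\theta m/2$ of the exposed columns are reducible.

Put $\eta'=\eta\theta/12$. The probability that $\theta m/2$ columns are reducible, although each had conditional probability less than $e^{-\eta'm}$ of being so, is at most $2^me^{-\eta'\theta m^2/2}$. Outside this event, some column had conditional probability at least $e^{-\eta'm}$. Then there are $q_J\le Q$ and $\mathcal X_J\subset\Sigma^J$ of measure at least $e^{-\eta'm}/Q$ such that \eqref{eq:reducible} holds with $q'=q_J$ whenever the coordinates of that column in $J$ are replaced by a point of $\mathcal X_J$. Subtracting two such relations, we get $q_J(x-x')\in Bz+W$ for $x,x'\in\mathcal X_J$, where $z$ has integer coordinates in $[-2Q,2Q]$. Now take $\mathcal X=\prod_J\mathcal X_J$ and $q=\prod_Jq_J$.
\end{proof}

\subsection{Many box points force a small determinant}

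\begin{proof}[Proof of Proposition \ref{prop:good}]
Put $\theta=\delta/(2\log(2b+1))$, take $C_1=C_1(\theta)$, and let $C_2=C_1+4$. Choose $\eta$ sufficiently small in terms of $\delta$, $C_1$ and $\zeta$. Assume that $B$ is nonsingular and satisfies the conclusions of Lemmas \ref{lem:typical} and \ref{lem:relations}.

Let $B\Z^m\subset\Lambda\subset\Z^m$, and let $T$ be a real $m\times m$ matrix with $|TBe_j|\le1$ for all $j$. Suppose that more than $e^{\delta m}$ box points $y\in\Lambda$ satisfy $|Ty|\le1$. We claim that
\begin{equation}\label{eq:claim}
[\Z^m:\Lambda]\,\det(I+m^{-2C_2}T^\top T)^{1/2}<m^{\delta m}.
\end{equation}

Give $\Lambda$ the norm $(|y|^2+|Ty|^2)^{1/2}$, and apply Lemma \ref{lem:dense} with $\lambda=\log^2m$. We obtain $L\subset\Lambda$, with span $W_1$. By Odlyzko's bound, $e^{\delta m}\le e^{o(m)}(2b+1)^{\dim W_1}$, so $\dim W_1\ge2\theta m-o(m)$. If $\tau_i$ are the singular values of $T|_{W_1}$, the bound on the determinant of $L$ gives
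\begin{equation}\label{eq:three}
H(W_1)\cdot[W_1\cap\Z^m:L]\cdot\prod_i(1+\tau_i^2)^{1/2}\le\lambda^m=m^{o(m)}.
\end{equation}
Each of the three factors is at least $1$, and hence at most $\lambda^m$. By Theorem \ref{thm:cover} there is $W\in\mathcal N_m$ with $\dist(W,W_1)=o(m)$. Take $q$ and $\mathcal X$ from Lemma \ref{lem:relations}.

Fix $x_0\in\mathcal X$, and let $\mathcal S$ be the set of sums of $m$ elements of $\mathcal X-x_0$. By Lemma \ref{lem:sumset}, $|\mathcal S|\ge m^{(1-\delta/4)m}$. For each $x\in\mathcal S$ we can write
$$
qx=Bz+y,\qquad z\in\Z^m,\quad|z|\le m^{C_1+1},\qquad y\in W\cap\Z^m,\quad|y|\le R:=m^{C_1+3}.
$$
We partition $\mathcal S$ in three stages, one for each factor in \eqref{eq:three}.

First, the vectors $P_{W_1^\perp}y$ generate a lattice of rank $o(m)$. By Lemma \ref{lem:volume} and \eqref{eq:proj}, they take at most $(CR)^{o(m)}H(W_1)$ values. We partition by this value, so that within a class the differences of the $y$'s lie in $W_1\cap\Z^m$. Second, we partition each class by the coset of $y$ modulo $L$. Third, the vectors $Ty$ of a class lie in a translate of an ellipsoid with semi-axes $R\tau_i$. By comparing volumes, it can be covered by $C^m\prod_i(1+\tau_i^2)^{1/2}$ balls of radius $R$, and we partition accordingly.

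We obtain $m^{o(m)}$ classes. If $x,x'$ are in the same class, then
$$
q(x-x')\in B\Z^m+L\subset\Lambda,\qquad|T(x-x')|\le2m^{C_1+3/2}+2R\le m^{C_2}.
$$
The number of elements of $\Z^m/\Lambda$ killed by $q$ is at most $|G/qG|\le C^mm^{C_1\eta m}$. So by pigeonhole, $\Lambda$ contains at least $m^{(1-\delta/2)m}$ differences $w=x-x'$ with $|w|\le2bm^{3/2}$ and $|Tw|\le m^{C_2}$.

Now give $\Lambda$ the norm $(|w|^2+m^{-2C_2}|Tw|^2)^{1/2}$. Its determinant is the left side of \eqref{eq:claim}. The columns of $B$ have length at most $3bm$, and the points just found have length at most $3bm\sqrt m$. By Lemma \ref{lem:volume} the determinant is at most $C^mm^{\delta m/2}$. This proves \eqref{eq:claim}.

Taking $T=0$ gives (G1). For (G2), take $\Lambda=\Z^m$ and $T=m^{-2}B^{-1}$. If more than $e^{\delta m}$ box points satisfy $|B^{-1}x|\le m^2$, then by \eqref{eq:claim} the singular values of $B$ below $m^{1/3}$ have product at least $m^{-\delta m-(C_2+2)\eta m}$. Therefore
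$$
|\det B|\ge m^{(1-\eta)m/3-\delta m-(C_2+2)\eta m}\ge m^{m/4}.\qedhere
$$
\end{proof}

\section{A singular matrix has a predictable column}\label{sec:predict}

This section is deterministic. The marked rows and columns in the next statement are needed only to replace $\beta$ by $\beta_k$ when $k$ is bounded.

\begin{proposition}\label{prop:predict}
Fix $\eps>0$ and an integer $t_0\ge0$. There is $\delta>0$ such that, for large $m$, one can assign to each matrix $B$ a list $\mathcal L(B)$ of at most $e^{\eps m}$ vectors with the following property.

Let $A$ be an $(m+1)\times(m+1)$ matrix of rank $m$ with integer entries in $[-b,b]$. Let at most $t_0$ linearly independent columns and at most $t_0$ linearly independent rows be marked.
\begin{enumerate}
\item Suppose that $A$ is symmetric and its nonsingular principal minors of size $m$ are $\delta$-good. Then some unmarked column $j$, without its diagonal entry, lies in $\mathcal L(B_j)$, where $B_j$ is $A$ with row and column $j$ deleted.
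\item Suppose that all nonsingular $m\times m$ submatrices of $A$ and $A^\top$ are $\delta$-good. Then, after transposing $A$ if necessary, some unmarked column lies in the list assigned to the matrix of the other columns.
\end{enumerate}
\end{proposition}

\subsection{Construction of the lists}

Let $B$ be $\delta$-good with $\delta<1/100$. We write $\ord(x)$ for the order of $x\in\Z^m$ in $G$. It is the least common denominator of the coordinates of $B^{-1}x$.

\begin{lemma}\label{lem:order}
Let $x\mapsto\bar x$ be a homomorphism from $G$ onto a group $\bar G$. At most $e^{C\delta\log(1/\delta)m}$ box points $x$ satisfy $|\ord(\bar x)\,\bar G|\ge m^{\delta m}$, where $C$ is absolute.
\end{lemma}

\begin{proof}
Write $\ord(\bar x)=\prod_pp^{e_p}$, and let the subscript $p$ denote the $p$-primary component. Then $|\ord(\bar x)\bar G|=\prod_p|p^{e_p}\bar G_p|$. Choose a minimal set $\Pi$ of primes over which this product is at least $m^{\delta m}$. For $p\in\Pi$ the factor is at least $p$, so $p^{e_p+1}$ divides $|G|$. Minimality also gives $(|\Pi|-1)!<m^{\delta m}$, so $|\Pi|\le2\delta m$.

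The point $x$ lies in the lattice $\{y\in\Z^m:p^{e_p}\bar y_p=0\text{ for all }p\in\Pi\}$. This lattice contains $B\Z^m$ and has index at least $m^{\delta m}$. By (G1) it has at most $e^{\delta m}$ box points.

It remains to count the sets $\{(p,e_p):p\in\Pi\}$. Since $|G|\le m^m$, the primes up to $\sqrt m$ give at most $m^{2\sqrt m}$ choices. Also, there are at most $2m$ pairs $(p,e)$ with $p>\sqrt m$, $e\ge0$ and $p^{e+1}\mid|G|$, and we choose at most $2\delta m$ of them.
\end{proof}

\begin{lemma}\label{lem:isotropic}
Suppose that $B$ is symmetric and $|G|\ge m^{m/4}$. At most $e^{C\delta\log(1/\delta)m}$ box points $x$ satisfy both $x^\top B^{-1}x\in\Z$ and $\ord(x)\ge|G|^{2/5}$.
\end{lemma}

\begin{proof}
Let $x_1,x_2,x_3$ be such points, let $X$ be the matrix with these columns, and let $q_{ij}$ be the denominator of $x_i^\top B^{-1}x_j$. Each $q_{ij}$ divides $|G|$. By the Chinese remainder theorem, there is a symmetric integer matrix $D$ such that $\Gamma=X^\top B^{-1}X-D$ has zero diagonal and the numerators of its other entries are coprime to $|G|$. By the Schur complement formula,
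$$
2\Gamma_{12}\Gamma_{13}\Gamma_{23}\det B=\det\Gamma\det B=-\det\begin{pmatrix}B&X\\X^\top&D\end{pmatrix}\in\Z.
$$
Hence $q_{12}q_{13}q_{23}$ divides $2|G|$.

Call two of our points $x,y$ adjacent if $x^\top B^{-1}y$ has denominator at most $(2|G|)^{1/3}$. We have shown that any three points contain an adjacent pair. So there are at most two points such that every other point is adjacent to one of them.

Fix $x$, and let $\bar y=x^\top B^{-1}y\bmod1$. This maps $G$ onto a cyclic group $\bar G$ of order $\ord(x)$. If $y$ is adjacent to $x$, then
$$
|\ord(\bar y)\bar G|=\ord(x)/\ord(\bar y)\ge|G|^{1/15}/2\ge m^{\delta m}.
$$
Lemma \ref{lem:order} bounds the number of such $y$.
\end{proof}

Let $\gamma>0$ be small. For a $\delta$-good matrix $B$, let $\mathcal L(B)$ consist of the box points $x$ that satisfy at least one of the following conditions.
\begin{enumerate}
\item[(L1)] $|\det B|<m^{m/4}$ and $|B^{-1}x|\le m^2$.
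\item[(L2)] $|\ord(x)G|\ge m^{\delta m}$.
\item[(L3)] $B$ is symmetric, $|G|\ge m^{m/4}$, $x^\top B^{-1}x\in\Z$ and $\ord(x)\ge|G|^{2/5}$.
\item[(L4)] $x\equiv Bz\pmod p$ for a prime $p>2b$ dividing $|G|$ and an integer vector $z$ with at most $\gamma m$ nonzero coordinates.
\end{enumerate}
The first three conditions are counted by (G2) and Lemmas \ref{lem:order} and \ref{lem:isotropic}. By Odlyzko's bound over $\mathbb F_p$, at most $m^2\binom m{\lfloor\gamma m\rfloor}(2b+1)^{\gamma m}$ box points satisfy (L4). We fix $\gamma$ so that $|\mathcal L(B)|\le e^{\eps m/2}$ for all sufficiently small $\delta$.

\subsection{Finding the column}

\begin{proof}[Proof of Proposition \ref{prop:predict}]
Let $v$ and $u$ be primitive integer vectors spanning $\ker A$ and $\ker A^\top$. The adjugate of $A$ is $\pm g\,vu^\top$ for a positive integer $g$.

The marked columns have a nonzero maximal minor $\nu$, with $|\nu|\le t_0!\,b^{t_0}$; take $\nu=1$ if none is marked. By Cramer's rule and $Av=0$, $\nu$ times each marked coordinate of $v$ is a combination of the unmarked coordinates with bounded integer coefficients. Hence
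\begin{equation}\label{eq:unmarked}
\gcd(v_j:j\text{ unmarked})\text{ divides }\nu,\qquad|v|\le m^2\max_{j\text{ unmarked}}|v_j|.
\end{equation}

(1) Here we take $u=v$. Let $x_j$ be column $j$ without its diagonal entry, and let $v^{(j)}$ be $v$ without its $j$th coordinate. If $v_j\ne0$, then $B_j$ is nonsingular and
\begin{equation}\label{eq:cofactor}
v_jx_j=-B_jv^{(j)},\qquad\ord(x_j)=|v_j|,\qquad g\mid\det B_j.
\end{equation}
More precisely, $|\det B_j|=gv_j^2$. We write $G$ for the group of the minor $B_j$ under consideration.

\emph{Case 1: $g\ge m^{m/20}$.} Put $p_0=\max(2b,t_0!\,b^{t_0})$, and let $g_p$ be the $p$-part of $g$. There are three possibilities.

Suppose that $g_p\ge g^{1/(2p_0)}$ for some prime $p\le p_0$. By \eqref{eq:unmarked}, there is an unmarked $j$ such that $v_j\neq0$ and the $p$-part of $v_j$ divides $\nu$. Since $G$ has $m$ generators, $|v_jG|\ge g_p|\nu|^{-m}$. So $x_j$ satisfies (L2) if $\delta$ is small.

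Suppose that for some prime $p>p_0$ dividing $g$, at most $\gamma m$ coordinates of $v$ are nonzero modulo $p$. By \eqref{eq:unmarked}, one of them has an unmarked index $j$. Then $x_j$ satisfies (L4), by \eqref{eq:cofactor}.

If neither holds, then $\prod_{p>p_0}g_p\ge g^{1/2}$. Also, for each prime $p>p_0$ dividing $g$, at least $\gamma(m+1)/2$ unmarked indices $j$ have $p\nmid v_j$. By averaging, some unmarked $j$ has $\prod_{p\nmid v_j}g_p\ge g^{\gamma/4}$. Then $v_j\ne0$ and $|v_jG|\ge g^{\gamma/4}$. So $x_j$ satisfies (L2) if $\delta$ is small.

In the remaining cases, let $j$ be an unmarked index with $|v_j|$ largest.

\emph{Case 2: $|\det B_j|<m^{m/4}$.} Then $x_j$ satisfies (L1), by \eqref{eq:unmarked} and \eqref{eq:cofactor}.

\emph{Case 3: $g<m^{m/20}$ and $|G|\ge m^{m/4}$.} Then $g\le|G|^{1/5}$, so $\ord(x_j)=(|G|/g)^{1/2}\ge|G|^{2/5}$. Since $A$ is singular, $x_j^\top B_j^{-1}x_j=a_{jj}\in\Z$. So $x_j$ satisfies (L3).

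(2) Let $i$ be an unmarked row with $|u_i|$ largest; then $u_i\ne0$. Now let $B_j$ be $A$ with row $i$ and column $j$ deleted, and let $x_j$ be column $j$ without its $i$th entry. Then $|\det B_j|=g|u_iv_j|$, and \eqref{eq:cofactor} holds when $v_j\ne0$. Cases 1 and 2 used only \eqref{eq:unmarked} and \eqref{eq:cofactor}, so they again give an unmarked $j$ with $x_j\in\mathcal L(B_j)$.

In Case 3 we have $|u_iv_j|\ge m^{m/5}$. After transposing if necessary, $|u_i|\ge m^{m/10}$. Both $x_j$ and the columns of $B_j$ lie in the lattice
$$
\{y\in\Z^m:\langle u^{(i)},y\rangle\equiv0\pmod{u_i}\},
$$
which has index $|u_i|$. By (G1) it has at most $e^{\delta m}$ box points. The columns other than $j$ determine $\pm u$, so together with $i$ they determine this lattice.

In every case, given $i$ and the other columns, $x_j$ lies in a set of size at most $e^{\eps m/2}+e^{\delta m}$. Taking the union over $i$ and over the value of $a_{ij}$ gives the required list. Matrices to which none of these constructions applies receive the empty list.
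\end{proof}

\section{The rank of random matrices and random graphs}\label{sec:final}

\subsection{Upper bounds}

We treat the two models together. A \emph{line} is a row or a column. In the symmetric model all submatrices are principal, row $j$ and column $j$ count as the same line, and lines do not include their diagonal entry.

Fix a small $\eps>0$ and an integer $t_0$, and take $\delta$ from Proposition \ref{prop:predict}. Let $\mathcal G$ be the event that the $n\times n$ matrix has rank at least $(1-\eps)n$, and that all its nonsingular submatrices of size at least $n/2$, and their transposes, are $\delta$-good. By Propositions \ref{prop:linear} and \ref{prop:good} and a union bound, $\PP(\mathcal G^c)\le e^{-cn^2}$.

Suppose that $\mathcal G$ holds. Let $A'$ be a singular square submatrix of size at least $(1-\eps)n$, in which at most $t_0$ independent columns and at most $t_0$ independent rows are marked. Its rank $m$ is at least $(1-3\eps)n$. Extend the marked columns to a column basis and the marked rows to a row basis, using the same indices in the symmetric model. These bases intersect in a nonsingular matrix. Adding one more row and column gives a matrix to which Proposition \ref{prop:predict} applies.

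Take the union of the resulting lists over all possible positions of this matrix, and over all values of the at most $3\eps n$ remaining entries of the line. We conclude that some unmarked line of $A'$ is \emph{predictable}: it lies in a list of size $e^{\eps'n}$ determined by its position and the other entries of $A'$. Here $\eps'=O_b(\eps\log(1/\eps))$.

\begin{lemma}\label{lem:small}
For every $\xi>0$ there is $\kappa>0$ such that, in both models, the corank is at least $k$ with probability at most $\beta^{(1-\xi)kn}$ for all $1\le k\le\kappa n$.
\end{lemma}

\begin{proof}
Take $t_0=0$ and $\kappa\le\eps$. Suppose that $\mathcal G$ holds and the corank is at least $k$. Delete a predictable line. In the independent model, also delete any line of the other type, so that the matrix stays square. The corank drops by at most one, so we can do this $k$ times.

Fix the deleted positions, in at most $(2n^2)^k$ ways. Let $y_1,\dots,y_k$ be the predictable lines, each restricted to the submatrix from which it was deleted. They occupy disjoint sets of at least $n-k$ independent entries. The list for $y_s$ does not depend on $y_1,\dots,y_s$. Expose all other entries first, and then $y_k,\dots,y_1$. The probability is at most
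$$
\big(2n^2e^{\eps'n}\beta^{n-k}\big)^k+e^{-cn^2}.
$$
Choose $\eps$ small in terms of $\xi$, and then $\kappa$ small in terms of $c$.
\end{proof}

\begin{lemma}\label{lem:fixed}
For fixed $k$, in both models, the corank is at least $k$ with probability at most $\beta_k^{kn}e^{o(n)}$.
\end{lemma}

\begin{proof}
Let $h=-\E\log\mu(\zeta)$. By Jensen's inequality, $e^{-h}\le\beta_k$. Mark a line if its entries $y_i$ satisfy $\prod_i\mu(y_i)>e^{-(h-\eps)n}$. Any $t_0$ given columns are independent once $t_0$ entries of each are discarded. So by Hoeffding's inequality, more than $t_0$ columns or more than $t_0$ rows are marked with probability at most $2n^{t_0}e^{-c_\zeta\eps^2t_0n}$. Choose $t_0$ so that this is at most $\beta_k^{kn}$. Assume from now on that this event does not occur, that $\mathcal G$ holds, and that the corank is at least $k$.

We again make $k$ deletions. If the marked columns of the current submatrix are dependent, delete one that is a combination of the others. Otherwise, if the marked rows are dependent, do the same with a row. Otherwise delete a predictable unmarked line. In the independent model, also delete an unmarked line of the other type. Let $s_1,s_2,s_3$ count the steps of the three kinds, so $s_1+s_2+s_3=k$. In the symmetric model $s_2=0$. Fix the marked lines and the kinds and positions of the deletions, in $n^{O(1)}$ ways.

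Consider the block formed by the marked columns and the unmarked rows that are never deleted. It has $n-O(1)$ independent rows, and they span a subspace of codimension at least $s_1$. There are $O(1)$ possibilities for this subspace, since the block has at most $t_0$ columns. By Lemma \ref{lem:subspace}, this event has probability $O(\beta_k^{s_1n})$. In the independent model, the corresponding block for the marked rows is disjoint from the first and gives a factor $O(\beta_k^{s_2n})$.

The $s_3$ predictable lines are disjoint from these blocks. Expose them last, in reverse order as before. Each is an unmarked line with $O(1)$ entries removed, so it takes a value of probability $O(e^{-(h-\eps)n})$ from a list of size $e^{\eps'n}$. The total probability is at most $n^{O(1)}\beta_k^{kn}e^{k(\eps+\eps')n}$. Let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{thm:main}, \ref{thm:general} and \ref{thm:iid}]
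The bound in Theorem \ref{thm:general} is part of Proposition \ref{prop:linear}. For the other two, fix $\xi>0$, take $\kappa$ from Lemma \ref{lem:small}, and choose $k_0$ such that $\beta\le\beta_k^{1-\xi}$ for $k\ge k_0$. Use Lemma \ref{lem:fixed} for $k<k_0$, Lemma \ref{lem:small} for $k_0\le k\le\kappa n$, and Proposition \ref{prop:linear} for $k>\kappa n$. Since $kn/2\le\Phi(n,k)\le kn$, letting $\xi\to0$ gives the claims.
\end{proof}

\subsection{Lower bounds}

\begin{proof}[Proof of the lower bounds in Theorems \ref{thm:main}, \ref{thm:general} and \ref{thm:iid}]
In the independent model, the first $k$ rows vanish with probability $\mu(0)^{kn}$, and the first $k+1$ rows agree with probability $(\sum_a\mu(a)^{k+1})^n$. The larger of these is $\beta_k^{kn}$.

For $A\in\Sym_n(\zeta)$, the first $k$ rows vanish with probability $\mu(0)^{kn-k(k-1)/2}$. The first $k+1$ rows agree with probability at least
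$$
\beta^{(k+1)(k+2)/2}\Big(\sum_a\mu(a)^{k+1}\Big)^{n-k-1}.
$$
So the corank is at least $k$ with probability at least $\beta_k^{kn-k^2/2+O(k)}$.

Next let $w=\lceil(n+k+1)/2\rceil\le n$. If the leading $w\times w$ block is constant, then $\Rank A\le1+2(n-w)\le n-k$. This has probability at least $\beta^{w(w+1)/2}\ge\beta_k^{(n+k)^2/8+O(n)}$, which completes the proof of Theorem \ref{thm:main}. These bounds hold for any $\zeta$ with $\beta\in(0,1)$, and $\beta_k\ge\beta^{1+1/k}$. So they also give the lower bound $\beta^{\Phi(n,k)+O(n)}$ for Theorem \ref{thm:general}.
\end{proof}

\subsection{The case of random graphs}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
The adjacency matrix is the symmetric model with zero diagonal and $\zeta\sim\operatorname{Ber}(p)$. Here $\beta_k=1-p$ if $p\le1/2$, and $\beta_k^k=p^{k+1}+(1-p)^{k+1}$ if $p>1/2$. The upper bounds above were proved for all $k\le n$ and every fixed diagonal, so only the lower bounds remain.

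If $p\le1/2$, use $k$ isolated vertices, or an independent set of size $\lceil(n+k)/2\rceil$.

Let $p>1/2$. If $k\le\sqrt n$, use $k+1$ pairwise non-adjacent vertices with the same neighbourhood. This has probability $\beta_k^{k(n-k-1)}(1-p)^{k(k+1)/2}$. If $k>\sqrt n$, then $\beta_k=p-o(1)$. Put $s=\lfloor\min(\omega(n),n^{1/4})\rfloor$. We can require that $k+s$ given vertices induce a balanced complete $s$-partite graph and are joined to all other vertices. Alternatively, we can require that $\lceil(n+k+s)/2\rceil$ given vertices induce a balanced complete $s$-partite graph. Each event forces rank at most $n-k$. The events prescribe $(1+o(1))(kn-k^2/2)$ and $(1+o(1))(n+k)^2/8$ pairs respectively, and only an $O(1/s)$ fraction of these pairs are non-edges. So one of them has probability $p^{(1+o(1))\Phi(n,k)}$.
\end{proof}

\section{Proof of technical results}\label{sec:tech}

\subsection{Covering the subspaces of small height}\label{sec:coverproof}

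We first build a net for matrix products by random rounding, a technique of Livshyts \cite{Liv} that is also used in \cite{Rud,Han}.

\begin{lemma}\label{lem:round}
Let $d\le n$ and $0<\eta<1$. There is a set of at most $(C\eta^{-1}\sqrt{n/d})^{2dn}$ matrices such that every product $X^\top Y$, with $X,Y\in\R^{d\times n}$ and $\|X\|_{HS},\|Y\|_{HS}\le1$, is within Hilbert--Schmidt distance $3\eta/\sqrt n$ of one of them.
\end{lemma}

\begin{proof}
Round the entries of $X$ to neighbouring multiples of $\eta/n$, independently and without bias. The result $\widetilde X$ satisfies $\|\widetilde X\|_{HS}\le2$ and $\E\|(X-\widetilde X)^\top Y\|_{HS}^2\le\eta^2/n$. Fix an outcome with error at most $\eta/\sqrt n$. Round $Y$ in the same way, so that $\|\widetilde X^\top(Y-\widetilde Y)\|_{HS}\le2\eta/\sqrt n$. Each of $\widetilde X,\widetilde Y$ corresponds to an integer point in a ball of radius $2n/\eta$ in $\R^{dn}$. There are at most $(C\eta^{-1}\sqrt{n/d})^{dn}$ such points.
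\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Put $\Delta=e^{2\ell n}$, $Q=\lceil e^{\ell^3}\rceil=n^{o(1)}$ and $d=\lceil6n/\ell^4\rceil$. Let $H(W)\le e^{\ell n}$ and $P=P_W$. We will show that $P$ differs by a matrix of rank at most $2d$ from one of $\exp(Cn^2/\ell)$ fixed matrices. Choosing one $W$ for each matrix that occurs then gives $\mathcal N_n$.

\emph{Step 1: short relations.} The classes $g_j$ of $Pe_j$ modulo $\Z^n$ generate a group of order $H(W)^2\le\Delta$. Choose a maximal set $S\subset[n]$ such that the sums $\sum_{i\in S}z_ig_i$, with integers $0\le z_i\le Q$, are distinct. Then $s=|S|\le2n/\ell^2$. By maximality, for each $j\in[n]$ there are $1\le q_j\le Q$ and $z_j\in\Z^S\cap[-Q,Q]^S$ with $q_jg_j=\sum_{i\in S}z_j(i)g_i$.

Put $P_0=P_{S\times S}$, and let $u_j\in\R^S$ be the restriction of $q_jPe_j$ to $S$. Then $|u_j|\le Q$. Since $P$ is symmetric,
\begin{equation}\label{eq:rel}
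u_j\equiv P_0z_j\pmod{\Z^S},\qquad q_jq_lP_{jl}\equiv\langle z_l,u_j\rangle\pmod1.
\end{equation}
Call a pair $(z,u)$ \emph{admissible} if $z\in\Z^S\cap[-Q,Q]^S$, $|u|\le Q$ and $u\equiv P_0z\pmod{\Z^S}$. As $P_0$ is symmetric, any two admissible pairs satisfy
\begin{equation}\label{eq:recip}
\langle z,u'\rangle\equiv\langle z',u\rangle\pmod1.
\end{equation}

\emph{Step 2: splitting off a matrix of low rank.} The lattice $\Lambda=\Z^S+P_0\Z^S$ contains $\Z^S$ with index at most $\Delta$. So all its sublattices have determinant at least $1/\Delta$. Apply Lemma \ref{lem:dense} with $\lambda=n^{-1/3}$, and let $E$ be the span of the resulting sublattice. Then $\Delta^{-1}\le n^{-(\dim E)/3}$, so $\dim E\le d$. The points of $\Lambda$ of length at most $Q$ lie in at most $\exp(n^{3/4})$ translates of $E$.

For each translate containing the second member of an admissible pair, fix one such pair. We make these choices, and the choice of $E$, depend only on $S$ and on $P_0$ modulo integer matrices. Let $(z_j',u_j')$ be the pair chosen for the translate containing $u_j$. Put $\psi_j=u_j-u_j'\in E$, so that $|\psi_j|\le2Q$. By \eqref{eq:rel} and \eqref{eq:recip}, modulo $1$,
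$$
q_jq_lP_{jl}\equiv\langle z_l,\psi_j\rangle+\langle z_j',u_l\rangle=\langle z_j',u_l'\rangle+\langle\psi_j,z_l\rangle+\langle z_j',\psi_l\rangle.
$$
With $D=\operatorname{diag}(q_j)$ and $\Theta_{jl}=\langle z_j',u_l'\rangle$, this says that
\begin{equation}\label{eq:decomp}
DPD=\Theta+N+\Psi^\top Y+Y'^\top\Psi,\qquad N\in\Z^{n\times n}.
\end{equation}
Here $\Psi,Y,Y'$ are the $d\times n$ matrices whose columns are $\psi_j$, $P_Ez_j$ and $P_Ez_j'$, written in an orthonormal basis of $E$ and padded with zeros. Thus $P-D^{-1}(\Theta+N)D^{-1}$ has rank at most $2d$.

\emph{Step 3: counting the triples $(D,\Theta,N)$.} There are at most $2^nQ^n$ choices for $S$ and $D$. By duality and the Hermite normal form, at most $\Delta^{2s}$ lattices contain $\Z^S$ with index at most $\Delta$. Given $\Lambda$, there are at most $\Delta^s$ choices for $P_0$ modulo integer matrices. The translates containing the $u_j$ can be chosen in at most $\exp(n^{7/4})$ ways. These data determine $\Theta$. Since $s\log\Delta\le4n^2/\ell$, there are at most $\exp(Cn^2/\ell)$ pairs $(D,\Theta)$.

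Next, $\|\Psi\|_{HS}\le2Q\sqrt n$ and $\|Y\|_{HS},\|Y'\|_{HS}\le Qn$. Apply Lemma \ref{lem:round} with $\eta=Q^{-3}$ to both products in \eqref{eq:decomp}. Their sum is within distance $12n/Q$ of one of
$$
(C\ell^2Q^3)^{4dn}\le\exp(Cn^2/\ell)
$$
fixed matrices. Also $\|DPD\|_{HS}\le Q^2\sqrt n\le n/Q$. So, given $\Theta$, the matrix $N$ lies in one of $\exp(Cn^2/\ell)$ balls of radius $13n/Q$. Two integer matrices in such a ball differ by at most $w=\lceil(26n/Q)^2\rceil$ in the entrywise $\ell^1$ norm. Hence each ball contains at most $2^w\binom{n^2+w}w\le\exp(n^2/\ell)$ integer matrices. This completes the count.
\end{proof}

\subsection{The two inequalities for product measures}\label{sec:other}

\begin{proof}[Proof of Lemma \ref{lem:subspace}]
A coordinate that vanishes on $V$ contributes a factor $\mu(0)\le\beta_k$, and removing it lowers the codimension by one. So assume that there is no such coordinate and that $s\ge1$.

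Choose a set $I_0$ of $s$ coordinates that are determined on $V$ by the others. Each $i\in I_0$ is a nonzero linear function of the other coordinates, so it can be exchanged with one of them. This gives sets $I_0,\dots,I_s$ of size $s$, each determined on $V$ by its complement, such that every coordinate $l$ lies outside $n_l\ge1$ of them. Put $f_t(x)=\prod_{l\notin I_t}\mu(x_l)^{1/n_l}$, so that $\mu(x)=\prod_{t=0}^sf_t(x)$. By H\"older's inequality,
$$
\mu(V\cap\Sigma^m)\le\prod_{t=0}^s\Big(\sum_{x\in V\cap\Sigma^m}f_t(x)^{s+1}\Big)^{\frac1{s+1}}\le\prod_l\Big(\sum_a\mu(a)^{(s+1)/n_l}\Big)^{\frac{n_l}{s+1}}.
$$
For $0\le u\le k$, Jensen's inequality gives $\sum_a\mu(a)^{u+1}\le\beta_k^u$. So the last product is at most $\beta_k$ raised to the power $\sum_l(s+1-n_l)/(s+1)=s$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sumset}]
We tensorize a discrete inequality of Pr\'ekopa--Leindler type; see \cite{GMRSZ} for this method of bounding sumsets. Let $\mu_*$ be the smallest atom of $\zeta$. Put $\alpha=C\log m/m$, where $(1+\mu_*/2)^{C/2}\ge e$. We claim that for all $f_1,\dots,f_m:\Sigma\to[0,\infty)$,
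\begin{equation}\label{eq:PL}
\sum_z\ \max_{x_1+\dots+x_m=z}\ \prod_if_i(x_i)^\alpha\ge\frac1{2\alpha}\prod_i(\E f_i(\zeta))^\alpha.
\end{equation}
We may assume that $\E f_i(\zeta)=1$ for all $i$. Let $x_i^*$ maximize $f_i$, so $f_i(x_i^*)\ge1$. If $\min f_i<1/2$, then $f_i(x_i^*)\ge1+\mu_*/2$. If this happens for at least $m/2$ indices, the term $z=\sum_ix_i^*$ alone is at least $m\ge1/(2\alpha)$.

Otherwise at least $m/2$ of the functions are at least $1/2$ everywhere. Since $|\Sigma|\ge2$, for at least $m/4$ of them we can move $x_i^*$ within $\Sigma$ in one common direction. Moving $0,1,\dots,\lfloor1/\alpha\rfloor$ of these points gives distinct values of $z$, each contributing at least $1/2$. This proves \eqref{eq:PL}.

It follows by induction on $d$ that
$$
|\mathcal X_1+\dots+\mathcal X_m|\ge(2\alpha)^{-d}\prod_i\mu(\mathcal X_i)^\alpha\qquad\text{for all }\mathcal X_1,\dots,\mathcal X_m\subset\Sigma^d.
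$$
Indeed, split the sumset according to its last coordinate, and apply \eqref{eq:PL} with $f_i(x)$ equal to the measure of the slice of $\mathcal X_i$ at $x$. Taking $d=m$ and $\mathcal X_i=\mathcal X$ proves the lemma.
\end{proof}

\end{document}
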